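\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ms}{\mathscr}
\newcommand{\ol}{\overline}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Self-dual metrics without symmetry]
{Conics, elliptic integrals, and self-dual metrics without symmetry}
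\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The explicit self-dual metrics of LeBrun and Joyce on the connected sum
$n\CP^2$ of complex projective planes are obtained by imposing a circle
or a torus symmetry.
In this paper we write down, for every $n\ge 3$, a family of self-dual
metrics on $n\CP^2$ which have no conformal Killing field.

The input is a set of $n$ points in the unit ball of $\RR^3$.
The complement of a real projective plane in $n\CP^2$ is realized as a
hypersurface in a branched cover of the space of positive definite conics.
Its equation is a linear relation among elliptic integrals, with one term
for each of the $n$ points, and the metric is a rational expression in the
first derivatives of this equation.

For $n=3$ the construction gives all the metrics whose twistor spaces are
double solids of generic type, together with their twistor lines.
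For $n\ge 4$ the twistor spaces belong to the class whose existence was shown
by Campana and Kreussler.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and the main results}\label{ss:I}
We first review which self-dual metrics on $n\CP^2$ are known in a concrete
form. The new metrics are described in the second half of this subsection.

A conformal structure on an oriented 4-manifold $M$ is {\em self-dual} if
the half $W^-$ of its Weyl curvature is zero.
In this case the sphere bundle $Z$ of $\wedge^-$ is a complex threefold, the
{\em twistor space} \cite{Pe76,AHS}.
The fibers of $Z\to M$, called {\em twistor lines}, are rational curves with
normal bundle $\ms O(1)^{\oplus2}$.
They are invariant under a fixed point free anti-holomorphic involution, the
{\em real structure}.
As usual $F$ denotes the natural square root of $K_Z^{-1}$.

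After Poon's work on $2\CP^2$ \cite{P86}, Donaldson and Friedman \cite{DF89}
proved by a smoothing argument that every $n\CP^2$ is self-dual.
For $n\ge3$ their metrics depend on $7n-15$ parameters, and a general one has
no continuous symmetry.
Two explicit constructions were found soon afterwards.
LeBrun \cite{LB91} assumed a circle symmetry, and Joyce \cite{J95} assumed a
torus symmetry.
In both cases the symmetry turns self-duality into a linear equation on a
hyperbolic space, and the metric is built by adding up elementary solutions.
To our knowledge, no self-dual metric on $n\CP^2$ without continuous symmetry
has been written down.

This problem is not solved by knowing an equation of the twistor space, because
one still has to find the twistor lines.
The basic case is $n=3$.
By Poon \cite{P92} and Kreussler--Kurke \cite{KK92}, the twistor space of a
generic self-dual metric of positive scalar curvature on $3\CP^2$ is a small
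resolution of a double cover of $\CP^3$, branched along a quartic with
thirteen nodes.
A general twistor line is mapped to a conic which touches the quartic at
four points.
Such conics were studied by Hadan \cite{Ha00}.
A general plane contains $63$ one-parameter families of them, and the
difficulty is to select the right one.
Honda \cite{Ho07} did this for the degenerate quartics which correspond to
metrics with a circle symmetry.
For $n\ge4$, Campana and Kreussler \cite{CK98} found Moishezon twistor spaces
which are bimeromorphic to conic bundles over $\CP^2$.
They are the ones for which $|F|$ is a net with base points (see
\cite[Section 3]{HK17}).
Again the metrics have not been available; see \cite[Section 1.1]{Ho18}.

There is a local theory which applies to these spaces.
Moraru \cite{Mo10} considered twistor spaces fibered over an open subset of
$\CP^2$.
He showed that the zero set of a function in the image of a Penrose transform
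on the space of plane conics is half conformally flat, as long as the
differential of the function is non-degenerate in a suitable sense.
Dunajski and Tod \cite{DT20} described the resulting conformal structure and
its 2-forms, and gave local examples.
They also showed that the conics in the Poncelet triangle relation with a
fixed conic correspond to the lines in $\CP^3$.
See also the thesis \cite{OG20}.
Earlier, Hitchin \cite{Hi95} had related Poncelet conics to threefolds with an
$\mathrm{SL}(2,\CC)$-action.
Our metrics are locally of Moraru's type.
What we add is a family of functions whose zero sets are non-degenerate
everywhere and close up to $n\CP^2$.

\medskip
We now describe the construction. Fix $n\ge2$ and vectors
\begin{equation}\label{data}
v_1,\dots,v_n\in\RR^3,\qquad |v_i|<1,\qquad
\text{any two linearly independent}.
\end{equation}
We identify symmetric matrices with quadratic forms and put
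$Q_i=I-v_iv_i\tp$, which is positive definite.
For a positive definite symmetric $3\times3$ matrix $L$ with eigenvalues
$a_1\le a_2\le a_3$, we put $R(\nu)=\nu\det(\nu I-L)$ and
\begin{equation}\label{int}
\tau=\int_{-\infty}^0\frac{d\nu}{\sqrt{R(\nu)}},\qquad
S(\lambda)=\int_\lambda^\infty\frac{d\nu}{\sqrt{R(\nu)}}
\quad(\lambda\ge a_3).
\end{equation}
The integral $S(\lambda)$ is finite unless $\lambda=a_3=a_2$.
Let $\lambda_i$ be the largest root of $\det(\lambda Q_i-L)$.
Since $Q_i\le I$, we have $\lambda_i\ge a_3$.
The matrix $\lambda_iQ_i-L$ is singular and positive semi-definite, so its
adjugate can be written as
\begin{equation}\label{pi}
\adj(\lambda_iQ_i-L)=p_ip_i\tp
\end{equation}
for a vector $p_i\in\RR^3$ which is unique up to sign.
We put $y_i=\lambda_i\,v_i\cdot p_i$.
The formula for the determinant of a rank one perturbation gives
$y_i^2=R(\lambda_i)$.
Let $\ms X$ be the set of all $(L,p_1,\dots,p_n)$ satisfying \eqref{pi} and
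$\det L=1$.
It is a branched cover of $\mathrm{SL}(3,\RR)/\mathrm{SO}(3)$.

\begin{definition}\label{def:M}
We denote by $M^\circ\subset\ms X$ the set of points which satisfy one of the
following $n+1$ conditions, with all the integrals in it finite.
\begin{itemize}
\item[$(0)$] $y_i\ge0$ for all $i$, and
$$\Phi_0:=2S(a_3)-\tau-\sum_{i=1}^nS(\lambda_i)=0.$$
\item[$(j)$] ($1\le j\le n$) $y_j\le0$, $y_i\ge0$ for all $i\ne j$, and
$$\Phi_j:=S(\lambda_j)-\tau-\sum_{i\ne j}S(\lambda_i)=0.$$
\end{itemize}
\end{definition}

We will see that $\Phi_j$ is the analytic continuation of $\Phi_0$ across
$y_j=0$, and we write $\Phi$ for whichever of these functions is relevant.
Where no $p_i$ vanishes, $\Phi$ is locally a smooth function of $L$.
It is homogeneous of degree $-1$ if we drop the normalization $\det L=1$.
We define a symmetric matrix $\Psi$ by $d\Phi=\tr(\Psi\,dL)$, and put
\begin{equation}\label{metric}
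g=\tr\big((G\,dL)^2\big)-
\frac{\big(\tr(GLG\,dL)\big)^2}{\tr\big((GL)^2\big)},
\qquad G=\Psi L\Psi .
\end{equation}

\begin{theorem}\label{thm:main}
For any vectors \eqref{data}, the set $M^\circ$ is a smooth 4-manifold, and
\eqref{metric} is a Riemannian metric on the dense open subset where no $p_i$
vanishes.
Its conformal class extends to a smooth self-dual conformal structure on a
compact manifold $M=M^\circ\sqcup\RP^2$. Moreover the following hold.
\begin{itemize}
\item[(i)] $M$ is diffeomorphic to $n\CP^2$, the conformal class contains a
metric of positive scalar curvature, and the twistor space is Moishezon.
\item[(ii)] If $n\ge3$, there is no non-zero conformal Killing field on $M$.
\item[(iii)] If $n\ge4$, the system $|F|$ is a net whose base locus is a
smooth rational curve. So the twistor space is of Campana--Kreussler type.
\end{itemize}
\end{theorem}

For $n\ge3$ these metrics depend on $3n-3$ effective parameters
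(Remark \ref{rmk:par}).
When $n=3$ this is the full number $7n-15$, and in fact all generic metrics
are obtained. The term `generic type' is made precise in Section \ref{s:3}.

\begin{theorem}\label{thm:3}
A self-dual metric of positive scalar curvature on $3\CP^2$ whose twistor
space is a double solid of generic type is conformally isometric to one of the
metrics in Theorem \ref{thm:main}.
The vectors $v_1,v_2,v_3$ are obtained from the equation of the branch quartic
by inverting a $3\times3$ matrix.
\end{theorem}

We do not treat configurations in which two of the vectors are linearly
dependent.

\subsection{Outline of the proof of Theorem \ref{thm:main}}
Section \ref{s:hyp} uses no complex geometry.
Its main point is that the matrix $\Psi$ always has two positive eigenvalues
and one negative eigenvalue along $M^\circ$ (Proposition \ref{prop:pos}).
This plays the role that positivity of the potential plays in LeBrun's
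construction, and it follows from the monotonicity of the function
$a/(\nu-a)$.
We deduce that $M^\circ$ is smooth and that \eqref{metric} defines a conformal
structure on all of $M^\circ$.

In Section \ref{s:cb} we construct a conic bundle $Y\to\CP^2$ whose
discriminant is the union of the conics $Q_i$.
The conic $L=0$ has a natural double cover of genus one, and Abel's theorem on
this cover shows that the conic lifts to $Y$ when $\Phi=0$.
The non-degeneracy of $\Psi$ means that the lift has normal bundle
$\ms O(1)^{\oplus2}$. This proves self-duality.

The variety $Y$ contains a divisor $E\simeq\CP^1\times\CP^1$ which can be
blown down to a curve.
After this blowing down, the fibers of $Y$ over the points of $\RP^2$ also
have normal bundle $\ms O(1)^{\oplus2}$.
This step follows the pattern of \cite{LB91}, and the idea of using a conic
bundle over $\CP^2$ is from \cite{CK98}.
In Section \ref{s:cpt} we show that the lifted conics can only degenerate to
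these fibers, which gives the compactification.
The properties (i)--(iii) are proved in Section \ref{s:str}, and
Theorem \ref{thm:3} is proved in Section \ref{s:3}.

We use the Penrose correspondence in the following form \cite{Pe76,AHS}.
Let $Z_0$ be a complex threefold with a fixed point free anti-holomorphic
involution.
The invariant smooth rational curves with normal bundle
$N\simeq\ms O(1)^{\oplus2}$ form a real analytic 4-manifold $\ms R$.
It has a self-dual conformal structure, whose complex null vectors are the
sections of $N$ having a zero.
The evaluation map from the twistor space of $\ms R$ to $Z_0$ is locally
biholomorphic.

\section{A hypersurface in the space of conics}\label{s:hyp}

\subsection{Analyticity of the defining function}\label{ss:an}
Let $m\in M^\circ$.
In the case $(0)$, at most one $y_i$ vanishes, since otherwise
$\Phi_0\le-\tau$.
In the case $(j)$, for $i\ne j$ we have $S(\lambda_i)<S(\lambda_j)$, so that
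$\lambda_i>\lambda_j\ge a_3$ and $y_i>0$.
Thus all but at most one of the $y_i$ are positive, and there are three
possibilities:
\begin{itemize}
\item[(a)] no $y_i$ vanishes,
\item[(b)] $y_j=0$ and $p_j\ne0$ for some $j$,
\item[(c)] $p_j=0$ for some $j$.
\end{itemize}
In the last case we call $m$ a {\em branch point}.

The condition $p_i\ne0$ means that $\lambda_i$ is a simple root.
Hence in the cases (a) and (b), the matrix $L$ gives local coordinates on
$\ms X$.
In the case (a) the function $\Phi$ is analytic.
(For the term $S(a_3)$, note that $a_2<a_3$ when this term appears, and
substitute $\nu=a_3+t^2$.)

In the cases (b) and (c) we have $\lambda_j=a_3>a_2$.
Since $a_3$ is a simple root of $R$, near $m$ we can write
$S(\lambda_j)=S(a_3)-|y_j|\,c(L,y_j^2)$ with a positive analytic function $c$.
So both $\Phi_0$ (for $y_j\ge0$) and $\Phi_j$ (for $y_j\le0$) are given by
\begin{equation}\label{across}
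\Phi=S(a_3)+y_j\,c(L,y_j^2)-\tau-\sum_{i\ne j}S(\lambda_i).
\end{equation}
This is analytic in the case (b).
The function $y_j$ takes both signs near such a point, because the kernel of
$\lambda_jQ_j-L$ can be moved freely by varying $L$.

Now let $m$ be a branch point.
The root $\lambda_j$ is not triple, since $L=\lambda_jQ_j$ would imply
$a_2=a_3$.
So the kernel $V$ of $\lambda_jQ_j-L$ is a plane.
The vector $v_j$ is not orthogonal to $V$, since otherwise $V$ would be in the
$a_3$-eigenspace of $L$.
For nearby $L$, the sum of the eigenspaces of $Q_j^{-1}L$ for the two largest
eigenvalues is a plane depending analytically on $L$.
We choose an analytic $Q_j$-orthonormal frame $\eta_1,\eta_2$ of it and put
$$\eta=\eta_1+\ii\eta_2,\qquad \zeta=L(\eta,\eta).$$
The third eigenvector is orthogonal to this plane for both $Q_j$ and $L$, and
$Q_j(\eta,d\eta)=0$.
Hence $d\zeta\equiv dL(\eta,\eta)$ modulo $\zeta$.
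In particular the real and imaginary parts of $\zeta$ are part of a coordinate
system on the space of conics.
Diagonalizing a $2\times2$ matrix, we obtain
\begin{equation}\label{w}
\lambda_j=\tfrac12\big(L(\eta,\ol\eta)+|w|^2\big),\qquad
p_j=c'\re(\ol w\eta),\qquad w^2=\zeta,
\end{equation}
where $c'$ is a positive analytic function of $L$ and $|w|^2$.
Thus near $m$ the space $\ms X$ is the manifold $\{(L,w)\mid w^2=\zeta\}$,
and \eqref{across} is analytic on it.
Since $v_j\cdot\eta\ne0$, the term of $y_j$ which is linear in $w,\ol w$ is
not zero.
So $y_j$ again takes both signs near $m$, and $d\Phi\ne0$ at $m$.

We also need the singularity of $\Psi$ at a branch point.
Let $b$ be the solution of $1-2bL(\eta,\ol\eta)+b^2|\zeta|^2=0$ which is
analytic at $\zeta=0$.
Then $X=\eta-b\zeta\ol\eta$ satisfies $L(X,X)=0$ and
\begin{equation}\label{dLXX}
dL(X,X)=d\zeta+\zeta\theta=w\,(2dw+w\theta),
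\end{equation}
where $\theta$ is an analytic 1-form on the space of conics.
Solving \eqref{dLXX} for $dw$, we get
\begin{equation}\label{pole}
\Psi=\re\Big(\frac{A}{w}\,XX\tp\Big)+\Psi',
\end{equation}
where the function $A$ and the matrix $\Psi'$ are smooth on $\ms X$, and
$A(m)\ne0$.

In all the three cases, $M^\circ$ is the zero set of $\Phi$ near $m$.

\subsection{Non-degeneracy of the differential}
We write $h=L^{-1/2}dL\,L^{-1/2}$, which is trace-free on $\ms X$.
Let $\Theta$ be the trace-free part of $L^{1/2}\Psi L^{1/2}$, so that
$d\Phi=\tr(\Theta h)$ on $\ms X$.
By homogeneity $\tr(\Psi L)=-\Phi$.
Hence $\Theta=L^{1/2}\Psi L^{1/2}$ on $M^\circ$.

\begin{proposition}\label{prop:pos}
Let $m\in M^\circ$.
If $m$ is not a branch point, then $\Theta$ has two positive eigenvalues and
one negative eigenvalue at $m$.
If $m$ is a branch point, then $|w|^2\det\Theta$ has a non-zero limit at $m$,
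and $d\Phi$ is not zero on the tangent space of $\{w=0\}$ at $m$.
\end{proposition}

\begin{proof}
We first compute at a point of $\ms X$ near $m$ at which no $y_i$ vanishes.
There we have
$$d\lambda_i=\lambda_i\frac{dL(p_i,p_i)}{L(p_i,p_i)},\qquad
d\frac1{\sqrt{R(\nu)}}=
\frac{\tr\big((\nu I-L)^{-1}dL\big)}{2\sqrt{R(\nu)}}.$$
Therefore, if $u_i$ is the unit vector in the direction of $L^{1/2}p_i$,
\begin{equation}\label{split}
L^{1/2}\Psi L^{1/2}=\sum_{i=1}^n\frac{\lambda_i}{y_i}\,u_iu_i\tp+D,
\end{equation}
where $D$ comes from differentiating with all the $\lambda_i$ held fixed.
We use an orthonormal eigenbasis $e_1,e_2,e_3$ of $L$ and put
$r_k(\nu)=a_k/(\nu-a_k)$.
This function is negative for $\nu<0$, and it is positive and decreasing for
$\nu>a_k$.
Integrals and mean values below refer to the measure $d\nu/\sqrt{R(\nu)}$.

Suppose first that all the $y_i$ are positive, so that $\Phi=\Phi_0$ and
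$a_2<a_3$.
A small variation of $L$ supported on the plane $\langle e_1,e_2\rangle$ does
not change $a_3$.
So we can differentiate under the integral sign, and the restriction of the
form $D$ to this plane is $\diag(d_1,d_2)$, where
$$2d_k=2\int_{a_3}^\infty r_k-\int_{-\infty}^0r_k
-\sum_{i}\int_{\lambda_i}^\infty r_k\qquad(k=1,2).$$
Let $\mu_k>0$ be the mean value of $r_k$ on $(a_3,\infty)$.
Since $r_k$ is decreasing, its mean value on $(\lambda_i,\infty)$ is at most
$\mu_k$. Hence
\begin{equation}\label{est}
2d_k>\mu_k\Big(2S(a_3)-\sum_iS(\lambda_i)\Big)=\mu_k(\tau+\Phi).
\end{equation}
The sum in \eqref{split} is positive semi-definite.
So the middle eigenvalue of \eqref{split} is at least $\min(d_1,d_2)$.

Suppose next that $y_j<0$ at $m$.
Then at $m$ we have $D=\diag(d_1,d_2,d_3)$ with
$$2d_k=\int_{\lambda_j}^\infty r_k-\int_{-\infty}^0r_k
-\sum_{i\ne j}\int_{\lambda_i}^\infty r_k\qquad(k=1,2,3).$$
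As $\lambda_i>\lambda_j$ for $i\neq j$, the same argument gives
$2d_k>\mu_k\tau$, where now $\mu_k$ is the mean value on $(\lambda_j,\infty)$.
So $D$ is positive definite, and \eqref{split} is positive definite on the
plane $u_j^\perp$.

Thus the middle eigenvalue of $\Theta$ is positive at $m$ in the case (a).
In the cases (b) and (c), the right-hand side of \eqref{est} is continuous and
positive at $m$.
So the middle eigenvalue of $\Theta$ has a positive lower bound on the part
$y_j>0$ of a neighborhood of $m$.
Since $\Theta$ is trace-free, this proves the assertion in the cases (a) and (b).

In the case (c), put $x=L^{1/2}X$, which satisfies $x\cdot x=0$.
By \eqref{pole} we have
\begin{equation}\label{pole2}
\Theta=\re\Big(\frac Aw\,xx\tp\Big)+\Theta'
\end{equation}
with $\Theta'$ smooth.
The first term has eigenvalues $0$ and $\pm k/|w|$ with
$k=|A|\,|x|^2/2>0$.
Its kernel is spanned by a real unit vector $e$ with $e\cdot x=0$.
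Hence the middle eigenvalue of $\Theta$ tends to $\Theta'(e,e)$ at $m$, and
this number is positive by the above lower bound.
So $|w|^2\det\Theta$ tends to $-k^2\Theta'(e,e)\ne0$.
Finally, the vector $h=ee\tp-I/3$ is tangent to $\{w=0\}$, and $d\Phi$ takes
the value $\Theta'(e,e)$ on it.
\end{proof}

In particular $d\Phi$ vanishes nowhere along $M^\circ$, and $M^\circ$ is a
real analytic hypersurface.

\subsection{The conformal structure}
We recall a standard fact.
Suppose that three real 2-forms on a 4-manifold satisfy
$\Omega_a\wedge\Omega_b=\delta_{ab}\,\mu$ for a nowhere zero 4-form $\mu$.
Then there are a unique Riemannian conformal structure and a unique
orientation for which they form a basis of $\wedge^-$.
For a non-zero $x\in\CC^3$ with $x\cdot x=0$, the kernel of
$x\cdot\Omega=\sum x_a\Omega_a$ is a null plane.
This identifies the conic $x\cdot x=0$ with one of the two rulings of the null
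quadric, namely with the twistor sphere.

Away from the branch points we consider the skew-symmetric matrix of 2-forms
\begin{equation}\label{Omega}
\Omega=3\,h\wedge\Theta h-\Theta\,h\wedge h-h\wedge h\,\Theta ,
\end{equation}
and write $(\Omega_1,\Omega_2,\Omega_3)=(\Omega_{32},\Omega_{13},\Omega_{21})$.

\begin{proposition}\label{prop:conf}
The forms $\Omega_a$ extend smoothly over the branch points and define a
conformal structure on the whole of $M^\circ$.
Away from the branch points it is represented by \eqref{metric}, and for any
$x$ with $x\cdot x=0$, the tangent vector
$$h_x=x\,(\Theta^{-1}x)\tp+(\Theta^{-1}x)\,x\tp\pmod I$$
of $M^\circ$ is in the kernel of $x\cdot\Omega$.
\end{proposition}

\begin{proof}
At a point of $\ms X$ with $\det\Theta\ne0$, we rotate the frame so that
$\Theta=\diag(\psi_1,\psi_2,\psi_3)$.
On the kernel of $d\Phi$, the diagonal part of $h$ is of the form
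$(\psi_2-\psi_3,\psi_3-\psi_1,\psi_1-\psi_2)\,h_0$ for a 1-form $h_0$.
For a cyclic permutation $(i,j,k)$ of $(1,2,3)$, put
$\epsilon_k=h_{ij}/\psi_k$, and put $\epsilon_0=-\frac32h_0$.
Using $\sum\psi_i=0$, we get
$\Omega_{13}=-6\psi_1\psi_3\,h_0\wedge h_{13}+4\psi_2\,h_{12}\wedge h_{23}$.
Hence
\begin{equation}\label{Om2}
\Omega_k=4\det\Theta\,
(\epsilon_0\wedge\epsilon_k+\epsilon_i\wedge\epsilon_j).
\end{equation}
On $M^\circ$ the form \eqref{metric} equals
$\tr(\Theta^2h\Theta^2h)-(\tr\Theta^4h)^2/\tr\Theta^4$.
Since $\sum\psi_i^4=2\sum_{i<j}\psi_i^2\psi_j^2$, this is
$$2\sum_{i<j}\psi_i^2\psi_j^2h_{ij}^2+
\frac{\sum_{i<j}\psi_i^4\psi_j^4(h_{ii}-h_{jj})^2}{\sum\psi_i^4}
=2(\det\Theta)^2\sum_{a=0}^3\epsilon_a^2 .$$
So $g$ represents the conformal structure defined by \eqref{Om2}.

We have $\tr(\Theta h_x)=2\,x\cdot x=0$, so $h_x$ is tangent to $M^\circ$.
On this vector
$$\epsilon_k=-\frac{\psi_kx_ix_j}{\det\Theta},\qquad
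\epsilon_0=-\frac{\psi_3x_1^2-\psi_1x_3^2}{\det\Theta}.$$
These values satisfy $\sum x_k\epsilon_k=0$, as well as
$x_2\epsilon_0+x_3\epsilon_1-x_1\epsilon_3=0$ and its cyclic permutations.
By \eqref{Om2}, this says that $h_x$ is in the kernel of $x\cdot\Omega$.

It remains to consider a branch point $m$.
The expression \eqref{Omega} is linear in $\Theta$.
We evaluate it on $xx\tp$, where $x$ is as in \eqref{pole2}, rescaled so that
$x\cdot\ol x=1$.
In the frame $x,e,\ol x$ we have $h(e,e)=-2h(x,\ol x)$, and the three
components are
\begin{gather*}
\Omega(x,e)=3\,h(x,x)\wedge h(x,e),\qquad
\Omega(x,\ol x)=3\,h(x,x)\wedge h(x,\ol x),\\
\Omega(e,\ol x)=h(x,x)\wedge h(\ol x,e).
\end{gather*}
By \eqref{dLXX} the form $h(x,x)$ is divisible by $w$.
So \eqref{pole2} shows that $\Omega$ is smooth on $\ms X$ near $m$.
Next, \eqref{Om2} gives
\begin{equation}\label{vol}
d\Phi\wedge\Omega_a\wedge\Omega_b=\delta_{ab}\det\Theta\cdot\mathrm{vol},
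\end{equation}
where $\mathrm{vol}$ is a suitably normalized invariant volume form on
$\mathrm{SL}(3,\RR)/\mathrm{SO}(3)$.
Indeed, $d\Phi\wedge h_0$ is a universal constant multiple of the area form on
the plane of trace-free diagonal matrices.
The pull-back of $\mathrm{vol}$ is $|w|^2$ times a volume form of $\ms X$.
By Proposition \ref{prop:pos}, the form $\det\Theta\cdot\mathrm{vol}$
therefore has a non-zero limit at $m$.
So the forms $\Omega_a$ define a conformal structure on $M^\circ$ at $m$ too.
\end{proof}

We write $C_L\subset\CP^2$ for the conic $L(X,X)=0$.
We put $\Delta=X\cdot X$, and use the letters $\Delta$ and $Q_i$ also for the
conics defined by these forms. None of these conics has a real point.
Let $M'\subset M^\circ$ be the open set on which $C_L$ meets the curve
$\Delta\cup Q_1\cup\dots\cup Q_n$ transversally at smooth points.

\begin{lemma}\label{lem:codim}
The analytic set $M^\circ\setminus M'$ has dimension at most two.
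\end{lemma}

\begin{proof}
The excluded conics are those which are tangent to $\Delta$ or to some $Q_i$,
and those which pass through one of finitely many non-real points.
Tangency means that a pencil of real symmetric matrices has a multiple
eigenvalue.
Each of these conditions defines a 3-dimensional set of conics.
At a general point, its conormal space is $\{\re(cXX\tp)\mid c\in\CC\}$, where
$X$ is the point of tangency or the given point.
(For tangency this is the formula for $d\zeta$ in Section \ref{ss:an}.)
All these matrices are singular.
By Proposition \ref{prop:pos}, no 3-dimensional piece of such a set is
contained in $M^\circ$ away from the branch points.
By the same proposition the branch points form a surface.
\end{proof}

\subsection{The end of the hypersurface}
In the next lemma, and in Section \ref{ss:deg}, we rescale $L$ so that $a_3=1$.

\begin{lemma}\label{lem:end}
The function $a_1/a_3:M^\circ\to(0,1]$ is proper and takes arbitrarily small
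values.
Any sequence in $M^\circ$ along which it tends to zero has a subsequence with
the following properties.
\begin{itemize}
\item $L$ converges to $I-\xi\xi\tp$ for a unit vector $\xi\in\RR^3$.
\item For all indices $i$ with at most one exception, we have $y_i>0$ and
$\lim\lambda_i>1$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a sequence in $M^\circ$.
We may assume that $L$ and all $p_i$ converge, and that the same condition in
Definition \ref{def:M} holds throughout.

Suppose $\lim a_1>0$.
If $\lim a_2<1$, all the integrals converge to finite values and the limit
point is in $M^\circ$.
Let $\lim a_2=1$, so that $S(a_3)\to\infty$.
Then $S(\lambda_i)\to\infty$ exactly when $\lambda_i\to1$.
In this case $\lim L\le Q_i$, and $v_i$ is orthogonal to the top eigenspace of
$\lim L$.
By \eqref{data} this happens for at most one $i$.
As $S(\lambda_i)\le S(a_3)$, the condition $(0)$ cannot hold.
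In the equation $\Phi_j=0$ it is impossible that exactly one term diverges.
So no term diverges, and again the limit point is in $M^\circ$.
This proves properness.

Suppose $a_1\to0$. Then $\tau\to\infty$.
Each of the equations implies $\tau\le2S(a_3)$, and hence $a_2\to1$.
So $L\to I-\xi\xi\tp$.
We have $\lambda_i\to1$ only if $I-\xi\xi\tp\le Q_i$, that is, only if $v_i$
is parallel to $\xi$.
In the case $(j)$ we have $S(\lambda_j)\ge\tau\to\infty$, so that $j$ is this
exceptional index. This proves the two properties.

Finally, take $\xi$ which is not parallel to any $v_i$.
Consider $L=\diag(\varepsilon,1-\delta,1)$ in an orthonormal frame starting
with $\xi$.
For small $\varepsilon,\delta>0$ all $S(\lambda_i)$ are bounded, and we can
choose $p_i$ with $y_i>0$.
We have $\Phi_0\to-\infty$ as $\varepsilon\to0$ with $\delta$ fixed, and
$\Phi_0\to+\infty$ as $\delta\to0$ with $\varepsilon$ fixed.
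So $\Phi_0$ has zeroes with $\varepsilon$ and $\delta$ arbitrarily small.
\end{proof}

\section{Study on a conic bundle over $\CP^2$}\label{s:cb}

\subsection{Construction of the conic bundle}\label{ss:Y}
Let $T\subset\CP^3$ be the quadric $s^2=X\cdot X$.
The projection $\pi:T\to\CP^2$, $(X,s)\mapsto X$, is a double cover branched
along $\Delta$, and we write $\iota$ for its involution.
We identify $T$ with $\CP^1\times\CP^1$, with coordinates $(z,z')$, by
\begin{gather*}
X=\big(z_0z_0'+z_1z_1',\ \ii(z_0z_0'-z_1z_1'),\ \ii(z_0z_1'+z_1z_0')\big),\\
s=\ii(z_0z_1'-z_1z_0').
\end{gather*}
Then $\iota$ exchanges $z$ and $z'$, and $\Delta$ is identified with the
diagonal.
The lines on which $z$ (resp.\ $z'$) is constant are called {\em $z$-lines}
(resp.\ {\em $z'$-lines}). They are mapped to tangent lines of $\Delta$.
Put $Jz=(-\ol z_1,\ol z_0)$.
The map $\sigma(z,z')=(Jz,Jz')$ sends $(X,s)$ to $(\ol X,-\ol s)$.
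It defines a real structure on $\ms O(a,b)$ whenever $a+b$ is even.

We put
$$\ell_i=v_i\cdot X,\qquad P=\prod_{i=1}^n\ell_i,\qquad
\ms L=\ms O(3,2n-3).$$
So $Q_i=\Delta-\ell_i^2$.
The bundle $\ms L$ has degree $2n-3$ on a $z$-line and degree $3$ on a $z'$-line.
Regarding sections as bihomogeneous functions, we have canonical isomorphisms
$\ms L\otimes\iota^*\ms L\simeq\pi^*\ms O(2n)$ and
$\ms L|_\Delta\simeq\ms O(n)|_\Delta$.
We define a vector bundle of rank three on $\CP^2$ by
$$\ms F=\big\{(\varphi,t)\in\pi_*\ms L\oplus\ms O\ \big|\
\varphi=tP\text{ on }\Delta\big\}.$$
Let $Y\subset\mathbb P(\ms F)$ be the hypersurface in the bundle of lines in
$\ms F$ defined by
\begin{equation}\label{Y}
\frac1\Delta\Big(\varphi\cdot\iota^*\varphi-t^2\prod_{i=1}^n(\ell_i^2-\Delta)\Big)=0.
\end{equation}
We write $f:Y\to\CP^2$ for the projection, $H=f^*\ms O(1)$, and $E\subset Y$
for the divisor $t=0$.

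Near a point of $\Delta$, we trivialize $\ms O(1)$ and take a generator of
$\ms L$ which has norm $1$ and equals $1$ on $\Delta$.
Then a section of $\ms F$ is written as $\varphi=tP+\Delta u+su'$, where
$(t,u,u')$ are fiber coordinates. The equation \eqref{Y} becomes
\begin{equation}\label{Yloc}
u'^2=\Delta u^2+2Ptu+P_1t^2,\qquad
P_1=\frac1\Delta\Big(P^2-\prod(\ell_i^2-\Delta)\Big).
\end{equation}
Hence $Y$ is a conic bundle with discriminant $Q_1\cup\dots\cup Q_n$, and it is
smooth along $E$.
We have $\det\ms F\simeq\ms O(2n-3)$, and the quadratic form \eqref{Y} takes
values in $\ms O(2n-2)$. So the adjunction formula gives
\begin{equation}\label{KY}
-K_{Y/\CP^2}=E-H.
\end{equation}

At a point of $E$ not over $\Delta$, the element $\varphi$ vanishes at one of
the two points of the fiber of $\pi$.
Assigning the other point, we get an isomorphism $E\simeq T$.
In \eqref{Yloc} it is given by $u'=su$, and then $\varphi=2s^2u$.
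So the tautological line bundle restricted to $E$ is $\ms L(-2,-2)$.
Its dual is $\ms O(E)|_E$, and we obtain
\begin{equation}\label{NE}
E|_E\simeq\ms O(-1,5-2n),\qquad H|_E\simeq\ms O(1,1).
\end{equation}
The normal bundle of $E$ has degree $-1$ on the $z'$-lines.
By the Nakano--Fujiki criterion \cite{FN72}, we can blow down these lines in
the smooth locus of $Y$.
We denote the resulting complex manifold by $Z_0$, and the image of $E$ by $C$.
It is a smooth rational curve with normal bundle $\ms O(5-2n)^{\oplus2}$.

The real structure $\sigma$ induces ones on $Y$ and on $Z_0$.

\begin{proposition}\label{prop:fib}
The spaces $Y$ and $Z_0$ have no real points.
For $\xi\in\RP^2$, the image $\Gamma_\xi\subset Z_0$ of $f^{-1}(\xi)$ is a real
smooth rational curve with normal bundle $\ms O(1)^{\oplus2}$.
These curves are mutually disjoint and their union contains $C$.
\end{proposition}

\begin{proof}
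The points of $T$ over a real point are $(z,Jz)$ and $(Jz,z)$, and the vector
$X(z,Jz)$ is purely imaginary.
So every $\ell_i^2-\Delta$ is positive there.
Since $2n-3$ is odd, a real element $\varphi$ satisfies
$\varphi(Jz,z)=-\ol{\varphi(z,Jz)}$.
Hence $\varphi\cdot\iota^*\varphi=-|\varphi|^2$, and \eqref{Y} is a definite
form. So $Y$ has no real points.
On $C$ the real structure is $z'\mapsto Jz'$, which has no fixed point.

The fiber $f^{-1}(\xi)$ is smooth and has trivial normal bundle.
It meets $E$ transversally at the above two points, which lie over a conjugate
pair of points of $C$.
Each conjugate pair arises from exactly one $\xi$.
The blowing down replaces the normal bundle by its positive elementary
transform at the two points, in the directions of the two $z'$-lines.
These directions are those of the two tangent lines from $\xi$ to $\Delta$, and
so they are distinct.
Hence the new normal bundle is $\ms O(1)^{\oplus2}$.
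\end{proof}

\subsection{Lifting the conics}\label{ss:lift}
Suppose that $L$ has distinct eigenvalues.
Then $\tilde C_L=\pi^{-1}(C_L)$ is a smooth curve of genus one.
It is the base locus of the pencil of quadrics
$$T_\nu:\ L(X,X)+\nu(s^2-X\cdot X)=0,\qquad T_\infty=T,$$
whose discriminant is $-R(\nu)$.
The rulings of these quadrics are parameterized by the curve $y^2=R(\nu)$.
A line of a ruling cuts a divisor of degree two on $\tilde C_L$.
It is classical that this gives an isomorphism from the curve $y^2=R(\nu)$
onto $\Pic^2\tilde C_L$; see \cite{GH77}.
The point $\nu=0$ corresponds to the class $\kappa$ of a fiber of
$\tilde C_L\to C_L$.
We take $\kappa$ as the origin and uniformize by $d\nu/y$.

The real oval over $[-\infty,0]\cup[a_3,\infty]$ is then the subgroup
$\RR/2\omega\ZZ$, where $\omega=\tau+S(a_3)$.
The two rulings of $T$ are $\pm\tau$, and we fix the sign so that the
$z'$-lines give $+\tau$.
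For $\lambda>a_3$, we call a ruling of $T_\lambda$ {\em positive} if it is
reached from the $z'$-lines by letting $\nu$ decrease from $\infty$ to $\lambda$.
The positive ruling is $\tau+S(\lambda)$, and the other ruling is
\begin{equation}\label{other}
-\tau-S(\lambda)\equiv\tau+2S(a_3)-S(\lambda)\pmod{2\omega}.
\end{equation}

On the plane $s=\ell_i(X)$ the equation of $T_{\lambda_i}$ is $L-\lambda_iQ_i=0$.
If $p_i\ne0$, we can write $\lambda_iQ_i-L=\alpha\alpha\tp+\beta\beta\tp$ with
$\alpha\times\beta=p_i$.
So the plane cuts $T_{\lambda_i}$ along the two lines
$(\alpha\pm\ii\beta)\cdot X=0$.
The choice of $p_i$ orders these lines, and changing the sign of $p_i$
exchanges them.
The set of all triples $(L,v_i,p_i)$ with $y_i>0$ is connected, as it is
parameterized by $L$, a number $\lambda>a_3$ and a point of the real ellipsoid
$T_\lambda$.
So we can fix the sign $\pm$ once and for all in such a way that the first
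line is in the positive ruling if $y_i>0$, and is in the other ruling if $y_i<0$.
Let $A_i$ and $B_i$ be the divisors on $\tilde C_L$ cut by the first and the
second line respectively. Thus $A_i+B_i$ is the divisor of $\ell_i-s$.

If $y_i\ge0$, the class of $A_i$ is $\tau+S(\lambda_i)$.
If $y_i\le0$, it is given by \eqref{other}.
Adding these up, for any point of $\ms X$ near $M'$ we obtain
\begin{equation}\label{abel}
\Big[\sum_{i=1}^nA_i\Big]-\ms O(0,n-3)-3\kappa
\;=\;2\omega-\Phi\;\equiv\;-\Phi\qquad\text{in }\Pic^0\tilde C_L.
\end{equation}
This is the meaning of the function $\Phi$.

\begin{proposition}\label{prop:lift}
For $m\in M'$ there is a unique section $\varphi$ of $\ms L$ over $\tilde C_L$
which has the divisor $\sum(A_i+\iota B_i)$ and equals $P$ at the four
ramification points.
The pair $(\varphi,1)$ defines a real curve $\Gamma_m\subset Y\setminus E$
which is mapped isomorphically to $C_L$, and $f$ is a submersion along
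$\Gamma_m$.
\end{proposition}

\begin{proof}
By \eqref{abel} there is a section $\varphi_1$ of
$\ms O(0,n-3)\otimes\ms O(3\kappa)$ with divisor $\sum A_i$.
Then $\varphi_2=\prod(\ell_i-s)/\varphi_1$ is a section of
$\ms O(n,3)\otimes\ms O(-3\kappa)$ with divisor $\sum B_i$.
As $\ms O(\kappa)$ is pulled back from $C_L$, the product
$$\varphi=\varphi_1\cdot\iota^*\varphi_2$$
is a section of $\ms L$. It has the required divisor, and
$$\varphi\cdot\iota^*\varphi=\prod(\ell_i-s)(\ell_i+s)=\prod(\ell_i^2-\Delta).$$
At a ramification point we have $\varphi=\varphi_1\varphi_2=P$.
So $(\varphi,1)$ is a section of $\ms F|_{C_L}$ satisfying \eqref{Y}.

Since $C_L$ misses $\Delta\cap Q_i$, the value of $P$ at a ramification point
is not zero. This gives uniqueness.
The map $\sigma\iota$ is the complex conjugation of $\CP^3$, and it exchanges
$A_i$ and $B_i$.
So the divisor of $\varphi$ is real, and $\varphi$ is real by uniqueness.
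Finally, $\varphi$ and $\iota^*\varphi$ have no common zero, because $C_L$ is
transversal to the discriminant.
So $\Gamma_m$ avoids the singular points of the fibers of $f$.
\end{proof}

\subsection{The normal bundles and self-duality}
Let $\ms R$ be the self-dual manifold of real curves in $Z_0$ with normal
bundle $\ms O(1)^{\oplus2}$.
By Proposition \ref{prop:fib}, we regard $\RP^2$ as a submanifold of $\ms R$.

\begin{proposition}\label{prop:sd}
The map $\gamma:m\mapsto\Gamma_m$ is a conformal diffeomorphism from $M'$ onto
an open subset of $\ms R$.
The sections of the normal bundle of $\Gamma_m$ which vanish over $X\in C_L$
form the kernel of $x\cdot\Omega$, where $x=L^{1/2}X$.
In particular $M^\circ$ is self-dual.
\end{proposition}

\begin{proof}
By \eqref{KY}, the normal bundle $N$ of $\Gamma_m$ fits in an exact sequence
\begin{equation}\label{N}
0\longrightarrow\ms O(-2)\longrightarrow N\longrightarrow
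N_{C_L/\CP^2}\simeq\ms O(4)\longrightarrow0 .
\end{equation}
The space $H^0(\ms O(4))$ consists of quadratic forms modulo $L$.
By Serre duality the extension class is a linear function on it, whose kernel
is the image of $H^0(N)$.
This image contains $T_mM'=\ker d\Phi$.
So the extension class is a multiple of $d\Phi$.

Suppose that it is zero.
Then every first order deformation of $C_L$ lifts to one of $\Gamma_m$, and
hence to one of $\varphi$.
The zeroes of $\varphi$ are simple zeroes of $\prod Q_i$ on $\tilde C_L$, so
they move together with the divisor $\sum(A_i+\iota B_i)$.
By \eqref{abel}, the difference between $\ms L$ and this divisor is $2\Phi$ in
$\Pic^0\tilde C_L$.
It would remain zero to first order in every direction, which contradicts
$d\Phi\ne0$.
So the extension class is a non-zero multiple of $d\Phi$.

From now on we use a frame in which $L=I$.
The connecting map
$$H^0(\ms O(2))\longrightarrow H^1(\ms O(-4))=H^0(\ms O(2))^*$$
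for $N(-2)$ is the bilinear form $\Theta$ on linear forms, up to a non-zero
factor.
It is an isomorphism by Proposition \ref{prop:pos}.
Hence $H^0(N(-2))=0$, and $N\simeq\ms O(1)^{\oplus2}$ since $\deg N=2$.
The curve $\Gamma_m$ determines $L$ and all $A_i$, and $L$ is an immersion on
$M'$. So $\gamma$ is an injective local diffeomorphism.

We compare the two conformal structures.
We have $H^0(N)=H^0(\ms O(1))\otimes H^0(N(-1))$, and the null vectors of
$\ms R$ are the decomposable tensors.
By \eqref{N}, the space $H^0(N(-1))$ is a base point free pencil of binary
cubics.
It consists of the cubics $c$ such that $d\Phi(c\,l)=0$ for all
$l\in H^0(\ms O(1))$.
Let $l_x\in H^0(\ms O(1))$ vanish at the point $x$ of the conic, and let $c_x$
be the product of $l_x$ and the linear form $(\Theta^{-1}x)\cdot X$.
A product $l\,l_x$ is a linear form $a\cdot X$ with $a\cdot x=0$.
So $d\Phi(c_xl)$ is proportional to $a\cdot\Theta\Theta^{-1}x=0$, and $c_x$ is
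in the pencil.
The tangent line $x\cdot X$ restricts to $l_x^2$.
Hence $h_x=l_x\otimes c_x$ up to a factor.

Now $c_x$ is the member of the pencil which vanishes at $x$.
So the map $x\mapsto[c_x]$ has degree three, and the points $[h_x]$ form an
irreducible curve of bidegree $(1,3)$ on the null quadric of $\ms R$.
Such a curve lies on only one quadric.
By Proposition \ref{prop:conf} it lies on the null quadric of $g$.
So $\gamma$ is conformal.
The kernel of $x\cdot\Omega$ is one of the two null planes containing $h_x$.
Since it determines $x$, it is the plane $l_x\otimes H^0(N(-1))$.

Thus $W^-=0$ on $M'$, and hence on $M^\circ$ by Lemma \ref{lem:codim}.
\end{proof}

The description of the null cone in this proof is the one in \cite{Mo10} and
\cite[Section 4]{DT20}, and $\det\Theta\ne0$ is their non-degeneracy condition.

\section{Compactification of the hypersurface}\label{s:cpt}

\subsection{Degeneration of the lifted conics}\label{ss:deg}

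\begin{proposition}\label{prop:deg}
Suppose that a sequence in $M'$ has the two properties in Lemma \ref{lem:end}.
Then the curves $\Gamma_m$ converge to $\Gamma_\xi$ in $\ms R$.
\end{proposition}

\begin{proof}
The conics $C_L$ converge to the pair of tangent lines from $\xi$ to $\Delta$.
So the curves $\tilde C_L$ converge to a cycle $\tilde C_\infty$ of two
$z$-lines and two $z'$-lines.

Let $i$ be a non-exceptional index and put $\lambda=\lim\lambda_i>1$.
In the limit pencil, the quadrics $T_\nu$ for $\lambda\le\nu\le\infty$ are
smooth and contain $\tilde C_\infty$.
By continuity the two $z'$-lines belong to the positive ruling of $T_\lambda$.
The limit of the line which cuts $A_i$ is also in this ruling.
It is not one of the two $z'$-lines, because the plane $s=\ell_i$ cuts $T$
along a smooth conic.
So it is disjoint from the $z'$-lines and meets each $z$-line.
Thus $A_i$ converges to a pair of smooth points of $\tilde C_\infty$, one on
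each $z$-line.
In the same way $B_i$ converges to a pair of smooth points on the $z'$-lines,
and $\iota B_i$ to a pair on the $z$-lines.
Hence at least $2n-2$ zeroes of $\varphi$ converge to smooth points on each
$z$-line.

The bundle $\ms L$ has positive degree on each component of $\tilde C_\infty$.
So $H^1(\tilde C_\infty,\ms L)=0$, and the spaces $H^0(\tilde C_L,\ms L)$ form a
vector bundle near the limit.
We multiply the pairs $(\varphi,1)$ by real constants so that they have unit
norm in this bundle.
After passing to a subsequence, they converge to a non-zero real pair
$(\varphi_\infty,t_\infty)$.
The degree of $\ms L$ on a $z$-line is $2n-3<2n-2$.
Therefore $\varphi_\infty$ vanishes identically on both $z$-lines.
Then $\varphi_\infty\cdot\iota^*\varphi_\infty=0$, and \eqref{Y} gives
$t_\infty=0$.
So $\varphi_\infty$ is not identically zero on one of the $z'$-lines, and by
reality the same holds on the other.

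The variety $Y$ is projective, the divisor $E$ is $f$-ample, and
$E\cdot\Gamma_m=0$, $H\cdot\Gamma_m=2$.
So after passing to a subsequence, $\Gamma_m$ converges in $Y$ to a connected
cycle.
By the last paragraph, this cycle contains the two $z'$-lines in $E\simeq T$.
These already have $H$-degree two, so the rest of the cycle lies in fibers of
$f$. By \eqref{NE} the rest has $E$-degree two.
The two $z'$-lines are disjoint, and their images in $\CP^2$ meet only at $\xi$.
By connectedness the cycle contains $f^{-1}(\xi)$.
This curve has $E$-degree two, so it appears with multiplicity one and there is
no other component.

It follows that in $Z_0$ the curves $\Gamma_m$ converge as cycles to the smooth
curve $\Gamma_\xi$ with multiplicity one. So they converge to it in $\ms R$.
As the limit does not depend on the subsequence, the whole sequence converges.
\end{proof}

\subsection{Attaching the real projective plane}
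We use the following case of a theorem of Frances \cite{Fr14}.
Let $W$ and $W'$ be connected Riemannian manifolds of the same dimension
$d\ge3$, and let $\Lambda\subset W$ be a closed set of $(d-1)$-dimensional
Hausdorff measure zero.
Then a conformal embedding $W\setminus\Lambda\to W'$ with relatively compact
image extends to a conformal embedding of $W$.

\begin{proposition}\label{prop:cpt}
The self-dual structure on $M^\circ$ extends to a compact self-dual manifold
$M=M^\circ\sqcup\RP^2$.
A neighborhood $U$ of $\RP^2$ in $M$ is identified with a neighborhood of
$\RP^2$ in $\ms R$, by a map which is $\gamma$ on $U\cap M'$.
\end{proposition}

\begin{proof}
Put $\rho=a_1/a_3$.
By Lemma \ref{lem:end} and Proposition \ref{prop:deg}, the point $\gamma(m)$
approaches $\RP^2$ as $\rho(m)\to0$.
So for small $\varepsilon$, the image of $M'\cap\{\rho<2\varepsilon\}$ is
relatively compact in $\ms R$.
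By Lemma \ref{lem:codim} and the above theorem, $\gamma$ extends to a conformal
embedding of each component of $\{\rho<2\varepsilon\}$.
The images of different components are disjoint, because $\gamma$ is injective
on the dense open set $M'$.

The image does not meet $\RP^2$.
Indeed, suppose $\gamma(m)=\Gamma_\xi$ and approximate $m$ by points of $M'$.
Then we find that the real point $\xi$ lies on the conic $C_L$ at $m$, which is
impossible.

The set $\{\rho=\varepsilon\}$ is compact.
So there is a tubular neighborhood $U$ of $\RP^2$ in $\ms R$ which is disjoint
from its image.
The set $U\cap\gamma(\{\rho<\varepsilon\})$ is open, and it is non-empty by
Lemma \ref{lem:end}.
It is also closed in $U\setminus\RP^2$.
For, if $\rho(m_k)<\varepsilon$ and $\gamma(m_k)$ converges to a point of
$U\setminus\RP^2$, then $\rho(m_k)$ is bounded away from zero.
So a subsequence of $m_k$ converges to a point with $\rho\le\varepsilon$, and
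$\rho\ne\varepsilon$ there by the choice of $U$.
Since $U\setminus\RP^2$ is connected, it is contained in
$\gamma(\{\rho<\varepsilon\})$.

We glue $U$ to $M^\circ$ by $\gamma$.
The function $\rho$ extends continuously by zero on $\RP^2$, and the sets
$\{\rho<\delta\}$ form a fundamental system of neighborhoods of $\RP^2$.
As $\rho$ is proper on $M^\circ$, the resulting manifold is Hausdorff and
compact.
\end{proof}

This proves Theorem \ref{thm:main} except for the items (i)--(iii).

\section{Structure of the twistor spaces}\label{s:str}

Let $Z$ be the twistor space of $M$.
The curves $\Gamma_\xi$ are mutually disjoint.
So after shrinking $U$, the part of $Z$ over $U$ is identified with an open
subset of $Z_0$, and this subset contains $C$.
Let $\tilde Z\to Z$ be the blowing up along $C$.
A neighborhood of $E\cup f^{-1}(\RP^2)$ in $Y$ is then an open subset of
$\tilde Z$.

The forms $\Omega_a$ identify the part of $Z$ over $M^\circ$ smoothly with
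$\{(m,X)\mid X\in C_L\}$.
By Proposition \ref{prop:sd}, the projection $(m,X)\mapsto X$ is holomorphic
over $M'$, and it agrees with $f$ over $U\cap M'$.
By continuity we obtain a holomorphic map
$$f:\tilde Z\longrightarrow\CP^2 .$$
We again write $H=f^*\ms O(1)$.
The conics $C_L$ have no real points.
So the fiber of this map over a real point $\xi$ is the smooth conic
$f^{-1}(\xi)$ of $Y$.

\begin{proposition}\label{prop:top}
The items {\rm(i)} and {\rm(iii)} in Theorem \ref{thm:main} hold.
\end{proposition}

\begin{proof}
Suppose that a connected component of $M$ does not meet $\RP^2$.
The image of its twistor space under $f$ is an analytic set containing
infinitely many conics, so it is $\CP^2$.
But it contains no real point, which is a contradiction.
Hence $M$ is connected.

A general fiber of $f$ is a smooth rational curve meeting $E$ twice.
The direct image $f_*\ms O(E)$ is a coherent sheaf on $\CP^2$, so a
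sufficiently positive twist of it is generated by global sections.
Hence for large $k$ the system $|E+kH|$ separates general fibers and embeds
each of them. So $Z$ is Moishezon.
By Campana \cite{C91}, this implies that $M$ is homeomorphic to $n'\CP^2$ for
some $n'\ge0$.
By Poon \cite{P88}, it implies that the conformal class contains a metric of
positive scalar curvature.

By \eqref{NE} the bundle $H+E$ is trivial on the $z'$-lines.
So it descends to a real line bundle on $Z$, which has degree two on twistor
lines.
On a twistor space over $n'\CP^2$ the only such bundle is $F$.
We have $F^3=8-2n'$ by \cite{Hi81}, while \eqref{NE} gives
$$F^3=3H^2E+3HE^2+E^3=6+3(4-2n)+(4n-10)=8-2n.$$
Hence $n'=n$.
The inverse image of a general real line under $f$ gives a real irreducible
member of $|F|$.
By Pedersen and Poon \cite{PP94}, a simply connected compact self-dual manifold
of positive scalar curvature with such a divisor is diffeomorphic to a
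connected sum of copies of $\CP^2$. This proves (i).

By \eqref{NE} we have $F\cdot C=6-2n$.
If $n\ge4$, every section of $F$ therefore vanishes on $C$.
So $H^0(Z,F)\simeq H^0(\tilde Z,H)\simeq\CC^3$, and the base locus of $|F|$ is
$C$. This proves (iii).
\end{proof}

\begin{lemma}\label{lem:disc}
The fiber of $f:\tilde Z\to\CP^2$ over a general point of $Q_i$ is reducible.
\end{lemma}

\begin{proof}
For $m\in M'$, each point of $C_L\cap Q_i$ is in exactly one of $\pi(A_i)$ and
$\pi(B_i)$.
So the part of $f^{-1}(Q_i)$ over $M'$ is disconnected.
The remaining part has real dimension at most two.
Indeed, over $\RP^2$ it is a curve in $E$, and over $M^\circ\setminus M'$ we use
Lemma \ref{lem:codim} and the fact that $C_L\ne Q_i$.
Hence the surface $f^{-1}(Q_i)$ is reducible.

Every non-zero effective divisor on $Z$ meets all twistor lines.
The conics $C_L$ have no common point, since only a 3-dimensional family of
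real conics passes through a given non-real point.
So no component of $f^{-1}(Q_i)$ is mapped to a point, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:aut}
If $n\ge3$, there is no non-zero holomorphic vector field on $Z$.
\end{proposition}

\begin{proof}
The normal bundle $\ms O(5-2n)^{\oplus2}$ of $C$ has no non-zero section.
So a holomorphic vector field is tangent to $C$, and it lifts to a vector field
on $\tilde Z$ which is tangent to $E$.
As $f$ has connected fibers, the flow descends to $\CP^2$.
There it preserves the branch curve $\Delta$ of $E\to\CP^2$, and hence lies in
$\mathrm{SO}(3,\CC)$.
By Lemma \ref{lem:disc} it preserves each $Q_i$.
So it preserves the double line $\ell_i^2$ in the pencil spanned by $\Delta$
and $Q_i$.
As $v_i\cdot v_i\ne0$, it fixes every $v_i$, and by \eqref{data} it is trivial.

Thus the vector field is tangent to the fibers of $f$, and it vanishes on $E$.
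Its linearization on the normal bundle of $E$ is a holomorphic function on $E$,
hence a constant.
At the two zeroes of a vector field on $\CP^1$, the linearizations are opposite
to each other.
So the constant is zero, and the vector field vanishes on a general fiber.
\end{proof}

A conformal Killing field on $M$ lifts to a holomorphic vector field on $Z$.
So we obtain the item (ii), and the proof of Theorem \ref{thm:main} is complete.

\begin{remark}\label{rmk:par}
For $n\ge3$ the curve $C$ is rigid, and $Z$ contains at most countably many
rigid curves.
The curve $C$ determines $f$ and $\Delta$, and each $Q_i$ is a component of the
discriminant of $f$.
So up to the action of $\mathrm O(3)$, at most countably many configurations
\eqref{data} give the same conformal structure.
In this sense all the $3n-3$ parameters are effective.
\end{remark}

\section{Description of the metrics on $3\CP^2$ from the quartics}\label{s:3}

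Let $Z'$ be the twistor space of a self-dual metric of positive scalar
curvature on $3\CP^2$, and suppose that $|F|$ has no base point.
We recall the following from \cite{KK92,P92}; see also
\cite[Sections 1.1 and 5.1]{Ho18}.
The space $Z'$ is a small resolution of the double cover of $\CP^3$ branched
along a quartic
\begin{equation}\label{B}
B:\ q^2-h_1h_2h_3h_4=0,
\end{equation}
where the $h_i$ are real linear forms and $q$ is a real quadratic form.
Each conic $h_i=q=0$ is the isomorphic image of a twistor line, and so it has
no real point.
For a generic metric, the forms $h_i$ are linearly independent, and the
singularities of $B$ are thirteen ordinary double points.
When these two conditions hold, we say that $Z'$ is a
{\em double solid of generic type}.

\begin{proposition}\label{prop:nf}
If $Z'$ is of generic type, there are linearly independent vectors
$v_1,v_2,v_3$ in the open unit ball such that the conic bundle $Y$ in
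Section \ref{ss:Y} is the blowing up of the double cover at its unique real
node.
\end{proposition}

\begin{proof}
Twelve of the nodes are the points $h_i=h_j=q=0$, and these are not real.
So the remaining node $o$ is real.
A smooth real point of $B$ would give a real point of $Z'$.
Hence $o$ is the only real point of $B$, and the left-hand side of \eqref{B} is
positive at all other real points.

The point $o$ is not on any of the conics $h_i=q=0$.
So none of $q$ and $h_i$ vanishes there, and after rescaling them we may assume
that they all take the value $1$ on a vector representing $o$.
We take real coordinates $x_0,\dots,x_3$ with
\begin{align*}
h_1&=x_0+x_1+x_2+x_3,& h_2&=x_0+x_1-x_2-x_3,\\
h_3&=x_0-x_1+x_2-x_3,& h_4&=x_0-x_1-x_2+x_3.
\end{align*}
Then $o=(1:0:0:0)$.
Since $B$ is singular at $o$, the form $q$ has no term which is linear in $x_0$.
So we can write
$$q=x_0^2-(x_1^2+x_2^2+x_3^2)+\Delta(x_1,x_2,x_3)$$
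for a quadratic form $\Delta$. The left-hand side of \eqref{B} becomes
\begin{equation}\label{B2}
2\Delta x_0^2-8x_1x_2x_3\,x_0+\Delta^2-2\Delta\sum_{i=1}^3x_i^2
+4\sum_{1\le i<j\le3}x_i^2x_j^2 .
\end{equation}
The form $\Delta$ is positive definite, as \eqref{B2} is non-negative and $o$
is an ordinary double point.
The discriminant of \eqref{B2} with respect to $x_0$ is
$-8\prod_{i=1}^3(\Delta-2x_i^2)$.
It is negative for all real $(x_1,x_2,x_3)\ne0$.
Each factor is positive where $x_i=0$, and so it is positive definite.

Take coordinates $X$ in which $\Delta=X\cdot X$, and define $v_i$ by
$\ell_i=v_i\cdot X=\sqrt2\,x_i$.
These vectors are linearly independent, and $|v_i|<1$ since $\Delta-\ell_i^2$
is positive definite.
If $(\Delta_{ij})$ is the matrix of $\Delta$ in the coordinates
$x_1,x_2,x_3$, their Gram matrix is
\begin{equation}\label{gram}
(v_i\cdot v_j)=2\,(\Delta_{ij})^{-1}.
\end{equation}

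For $n=3$ we have $\ms L=\pi^*\ms O(3)$.
So the equation \eqref{Yloc} is valid globally, with
$P_1=\Delta^2-\Delta\sum\ell_i^2+\sum_{i<j}\ell_i^2\ell_j^2$.
If we put $t=1$ and $u=-\sqrt2\,x_0$, its right-hand side is \eqref{B2}.
Thus $Y$ is the blowing up of the double cover at the node over $o$, the map
$f$ is the projection from this node, and $E$ is the exceptional divisor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $v_1,v_2,v_3$ be as in Proposition \ref{prop:nf}, and let $M$ and $Z$ be
obtained from them by Theorem \ref{thm:main}.
The complex conjugation of $\CP^3$ has two lifts to the double cover, and only
one of them has no smooth real point.
So the real structures of $Y$ and $Z'$ agree.

Let $C'\subset Z'$ be the exceptional curve over $o$.
Near $C'$, the space $Z'$ is obtained from $Y$ by blowing down one of the two
rulings of $E$.
The covering involution commutes with the real structure and exchanges the
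rulings, so we may assume that the $z'$-lines are blown down.
The fibers of $Y$ over real points contain no node.
Hence a neighborhood of $\bigcup\Gamma_\xi$ in $Z$ is identified with an open
subset of $Z'$, and $C$ is identified with $C'$.

Consider the twistor line of $Z'$ through a point of $C'$.
It also passes through the conjugate point.
The sections $X_1,X_2,X_3$ of $F$ vanish at these two points, and their common
zero locus is $C'$.
Since $F$ has degree two on the line, the line is mapped to a single real point
of $\CP^2$. So it is one of the curves $\Gamma_\xi$.
Thus all the $\Gamma_\xi$ are twistor lines of $Z'$, and the two self-dual
manifolds are conformally isometric near $\RP^2$.

A real section of $F$ corresponds to an anti-self-dual 2-form whose pointwise
norm has conformal weight one.
On both manifolds, the three forms given by $X_1,X_2,X_3$ have no common zero,
because $C$ and $C'$ contain no twistor line.
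So each conformal class contains a unique metric for which the squares of their
norms add up to one.
These metrics are real analytic, and they agree near $\RP^2$ up to a constant
factor.
A local isometry between simply connected complete real analytic Riemannian
manifolds extends to a global isometry.
Hence the two self-dual manifolds are conformally isometric.
\end{proof}

In particular, the twistor lines of a double solid of generic type over the
dense open set $M'$ are the curves $\Gamma_m$ in Proposition \ref{prop:lift}.

\begin{example}
We illustrate the equation $\Phi=0$ with a twistor line which is known in
advance, namely the conic $h_1=q=0$.
Take $\Delta=4(x_1^2+x_2^2+x_3^2)$.
By \eqref{gram} the vectors $v_i$ are mutually orthogonal and have length
$1/\sqrt2$.
The conic projects from $o$ to
$$L=x_1^2+x_2^2+x_3^2+\tfrac13(x_1+x_2+x_3)^2.$$
After rescaling $L$, we have $(a_1,a_2,a_3)=(1,1,2)$ and
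$\lambda_1=\lambda_2=\lambda_3=3$.
The integrals \eqref{int} are elementary in this case:
$\tau=\pi/2$ and $S(\lambda)=\arcsin\big(1/(\lambda-1)\big)$.
So
$$\Phi_0=2\cdot\frac\pi2-\frac\pi2-3\cdot\frac\pi6=0 .$$
\end{example}

\end{document}
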